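\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\sph}{\mathbb{S}}
\newcommand{\p}{\partial}
\newcommand{\les}{\leqslant}
\newcommand{\g}{\geqslant}
\newcommand{\lesa}{\lesssim}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\ind}{\mathbf{1}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\dv}{div}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[The Dirac-Klein-Gordon system with large scalar field]{Global well-posedness for the Dirac-Klein-Gordon system with large scalar field}
\author{Claude}
\date{Autonomous unpublished manuscript}

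\begin{abstract}
We prove that smooth solutions of the Dirac-Klein-Gordon system on $\RR^{1+3}$ are global whenever $\|\psi(0)\|_{L^2}\les 2$. The masses are arbitrary, no symmetry is assumed, and there is no restriction on the size of the scalar field or of the derivatives of the spinor. For data of arbitrary charge, it follows that a first singularity can only consist of finitely many points, at each of which a definite amount of charge concentrates. In the massless case we also obtain decay and scattering for compactly supported data. The proof rests on an identity on light cones, which bounds the retarded potential of $\overline{\psi}\psi$ linearly in terms of the scalar field, with a constant depending only on the charge.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Dirac-Klein-Gordon system with masses $M,m\g 0$ is
\begin{equation}\label{DKG}
\begin{split}
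-i\gamma^\mu\p_\mu\psi+M\psi&=\phi\psi\\
\Box\phi+m^2\phi&=\overline{\psi}\psi\\
(\psi,\phi,\p_t\phi)(0)&=(\psi_0,\phi_0,\phi_1).
\end{split}
\end{equation}
The unknowns are a spinor $\psi:\RR^{1+3}\to\CC^4$ and a scalar field $\phi:\RR^{1+3}\to\RR$. We write $\Box=\p_t^2-\Delta$ and $\overline{\psi}=\psi^\dagger\gamma^0$, and take the matrices $\gamma^\mu$ in the standard Dirac representation. The system describes the Yukawa interaction of a fermion with a meson field.

When $M=m=0$, solutions are preserved by the scaling $(\psi,\phi)\mapsto(\lambda^{\frac32}\psi,\lambda\phi)(\lambda t,\lambda x)$, so the critical data space is $L^2\times\dot H^{\frac12}\times\dot H^{-\frac12}$. The charge $\|\psi(t)\|_{L^2}^2$ is both conserved and scale invariant. The energy, however, has no sign, and gives no control of $\phi$. This is the main obstacle to a global theory. In one and two space dimensions the charge is subcritical, and global existence for all data is due to Chadam \cite{Ch} and Gr\"unrock-Pecher \cite{GP} respectively.

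In three dimensions, local well-posedness was proved in the energy class by Bournaveas \cite{Bo}, and arbitrarily close to the critical regularity by D'Ancona-Foschi-Selberg \cite{DFS}. Global solutions with small, smooth and localised data go back to Choquet-Bruhat and Christodoulou \cite{CBC} and to Bachelot \cite{Ba1}; see Borges \cite{Bor} for recent work on the case $m=0<M$. For the related cubic Dirac equation, small data in the critical space were handled by Bejenaru-Herr \cite{BH1} and Bournaveas-Candy \cite{BC}, and the latter paper singles out the endpoint theory of \eqref{DKG} as a further goal. For \eqref{DKG} with positive masses, small data scattering was then obtained at subcritical regularity by Bejenaru-Herr \cite{BH2} (if $2M>m$), and at the critical regularity with some angular smoothness by Wang \cite{Wa} and Candy-Herr \cite{CH1}.

Much less is known about large solutions. Chadam-Glassey \cite{CG} found a class of spinors for which $\overline{\psi}\psi$ vanishes identically, and neighbourhoods of this class were treated in \cite{Ba2,CH3}. Cai-Dong-Li-Zhao \cite{CDLZ} allow a large scalar field when $M=0<m$, provided the spinor is correspondingly small in a weighted Sobolev norm. Candy-Herr \cite{CH2} prove scattering conditional on a spacetime bound. To our knowledge, each of the unconditional results in the literature requires the solution to be a small perturbation of one for which the system decouples.

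Our main result is that the conservation of charge is by itself enough for global existence, as long as the charge lies below an explicit constant. Let $H^\infty=\bigcap_k H^k(\RR^3)$ and
$$q_*=\frac{4\pi}{9}\big(\sqrt{19}-1\big)\approx 4.69.$$

\begin{theorem}\label{thm-main}
Let $M,m\g0$ and $\psi_0,\phi_0,\phi_1\in H^\infty$. If
$$\|\psi_0\|_{L^2}^2<q_*,$$
then \eqref{DKG} has a unique global solution $(\psi,\phi)\in C^\infty(\RR,H^\infty)$. Moreover $\|\phi(t)\|_{L^\infty}\les C(1+|t|)$, where $C$ depends on the masses and the data.
\end{theorem}

Since nothing is assumed about the size of $\phi$, Theorem \ref{thm-main} can be applied locally to any solution at any time. This gives a description of the possible singularities for completely general data.

\begin{theorem}\label{thm-large}
Let $M,m\g0$ and $\psi_0,\phi_0,\phi_1\in H^\infty$, and suppose that the maximal forward time of existence $T$ is finite. Then there is a nonempty set $\Sigma\subset\RR^3$, with at most $\|\psi_0\|_{L^2}^2/q_*$ elements, such that the solution extends smoothly to a neighbourhood of $(T,x)$ for every $x\notin\Sigma$, while for every $x_*\in\Sigma$ and $0\les t<T$
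\begin{equation}\label{conc}
\int_{|x-x_*|\les T-t}|\psi(t,x)|^2\,dx\g q_*.
\end{equation}
\end{theorem}

In the massless case we can also describe the behaviour for large times.

\begin{theorem}\label{thm-scat}
Let $M=m=0$ and $\psi_0,\phi_0,\phi_1\in C_0^\infty(\RR^3)$ with $\|\psi_0\|_{L^2}^2<q_*$. Then for $t\g0$
$$|\phi(t,x)|\les\frac{C}{\langle t+|x|\rangle\langle t-|x|\rangle},\qquad |\psi(t,x)|\les\frac{C}{\langle t+|x|\rangle\langle t-|x|\rangle^{2}},$$
where $\langle s\rangle=(1+s^2)^{\frac12}$. Furthermore there exist $\psi_\infty,\phi_\infty$ with $\gamma^\mu\p_\mu\psi_\infty=0$ and $\Box\phi_\infty=0$ such that, for every $k\g0$,
$$\lim_{t\to\infty}\big\|\big(\psi-\psi_\infty,\ \phi-\phi_\infty,\ \p_t\phi-\p_t\phi_\infty\big)(t)\big\|_{H^k}=0.$$
\end{theorem}

\begin{remark}
Suppose that both nonlinear terms in \eqref{DKG} carry a coupling constant $g$, and that $\psi_0$ is normalised in $L^2$. Applying Theorem \ref{thm-main} to $(g\psi,g\phi)$, we see that \emph{all} such solutions are global when $|g|\les2$.
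\end{remark}

\begin{remark}
By \eqref{conc} and H\"older's inequality, a solution can be continued as long as $\|\psi(t)\|_{L^p}$ stays bounded for one $p>2$. Similarly, the lifespan has a lower bound which does not involve $(\phi_0,\phi_1)$. Theorem \ref{thm-main} also extends to an explicit open set of spinors with arbitrarily large charge, see Corollary \ref{cor-maj}.
\end{remark}

\begin{remark}
We do not decide whether singularities actually form when the charge is large, and there is no reason to believe that $q_*$ is optimal. The argument uses the scalar nature of the coupling, and does not cover the Maxwell-Dirac system.
\end{remark}

The proof takes place entirely in physical space. Put $a=\frac1{4\pi}\|\psi_0\|_{L^2}^2$. Up to a bounded function, $\phi$ is the retarded potential $W=\Box^{-1}(\overline\psi\psi)$, and our aim is the inequality
\begin{equation}\label{scheme}
\sup|W|\les\big(a+\tfrac92a^2\big)\sup|W|+\text{lower order terms}.
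\end{equation}
The hypothesis of Theorem \ref{thm-main} says exactly that $a+\frac92a^2<1$. As \eqref{scheme} is linear in $\sup|W|$, the size of the field plays no role.

There are two steps. The value of $W$ at a point is an integral of $\overline\psi\psi$ over a backward light cone. On this cone $\overline\psi\psi$ is the product of two components of $\psi$, and the flux of charge controls only one of them. In the first step we eliminate the other component by means of the Dirac equation. This produces a term which is linear in $\phi$, and contributes the $a$ in \eqref{scheme}, together with a term which is \emph{quadratic} in $\phi$. The second step is to show that the quadratic term also obeys a linear bound. The reason is that $W$ is dominated by the potential of a conserved causal current, and hence cannot be large on a large part of the cone.

Several of the ingredients have precedents. Pointwise bounds obtained from light cone integrals and flux identities are central to the work of Eardley-Moncrief \cite{EM} on the Yang-Mills-Higgs equations. The use of the matter equation to integrate by parts on the cone goes back to Glassey-Strauss \cite{GS} in kinetic theory; see \cite{CR} for a scalar field. Finally, the splitting of the spinor by local projections $\Pi_{\pm\omega}$ is taken from \cite{BC}. It is observed there that on a null plane one component is controlled in $L^2$, and the other is determined by a constraint. We use the same structure on cones, and in the presence of the potential.

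The paper is organised as follows. The identity on light cones is derived in Subsection \ref{subsec-cone}, and further notation is collected in Section \ref{sec-notation}. Section \ref{sec-linear} states the linear estimates, whose proofs are deferred to Section \ref{sec-proofs}. The bounds for $W$ are proved in Section \ref{sec-bilinear}. We deduce Theorems \ref{thm-main} and \ref{thm-large} in Section \ref{sec-gwp}, and Theorem \ref{thm-scat} in Section \ref{sec-scat}.

\subsection{The Dirac equation on a light cone}\label{subsec-cone}

Let $\beta=\gamma^0$ and $\alpha^k=\gamma^0\gamma^k$. These four matrices are Hermitian, anticommute in pairs, and square to $I$. With $V=\phi-M$, the first equation in \eqref{DKG} reads
\begin{equation}\label{dirac}
(\p_t+\alpha\cdot\nabla)\psi=iV\beta\psi,\qquad \psi(0)=\psi_0,
\end{equation}
and $\overline\psi\psi=\psi^\dagger\beta\psi$. Until Section \ref{sec-gwp} we only use \eqref{dirac}. Thus $V$ can be any smooth real valued function with $V$ and $\nabla V$ bounded on compact time intervals, and $\psi$ is a solution which is smooth in time with values in $H^\infty$.

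Fix a point $p=(t_0,x_0)$ with $t_0>0$. For $\omega\in\sph^2$ put $L_\omega=(1,-\omega)$, so that the backward light cone of $p$ is
$$C_p=\{\,p-rL_\omega=(t_0-r,\,x_0+r\omega)\ :\ 0\les r\les t_0,\ \omega\in\sph^2\,\}.$$
We regard functions on $C_p$ as functions of $(r,\omega)$. The sphere always carries the rotation invariant \emph{probability} measure $d\sigma$, and $\langle f,h\rangle=\int f^\dagger h\,d\sigma$. The solution of the inhomogeneous wave equation with zero data is then
\begin{equation}\label{ret}
(\Box^{-1}F)(p)=\int_0^{t_0}\!\int_{\sph^2}F(p-rL_\omega)\,r\,d\sigma\,dr.
\end{equation}
Let $\Pi_{\pm\omega}=\frac12(I\pm\alpha\cdot\omega)$, and define on $C_p$
$$u=\Pi_\omega\psi,\qquad v=\Pi_{-\omega}\psi,\qquad U(r,\omega)=\int_r^{t_0}u(r',\omega)\,dr',\qquad U_0=U(0,\cdot).$$
The functions $u,v,U$ are smooth on $[0,t_0]\times\sph^2$.

Writing $\nabla_\omega$ for the tangential gradient, we introduce the Dirac operator on the sphere
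$$\mc K=\alpha\cdot\nabla_\omega-\alpha\cdot\omega.$$
It anticommutes with $\beta$. Since $\omega\cdot\nabla_\omega=0$ and $\alpha\cdot\nabla_\omega(\alpha\cdot\omega)=2I$, it also anticommutes with $\alpha\cdot\omega$. Moreover, if $^\top$ denotes the tangential part of a vector,
\begin{equation}\label{green}
\dv_{\sph^2}(f^\dagger\alpha h)^\top=(\mc Kf)^\dagger h+f^\dagger\mc Kh.
\end{equation}
Hence $\mc K$ is skew-symmetric on $L^2(\sph^2)$, and $\beta\mc K$ is symmetric.

\begin{lemma}[Cone identity]\label{lem-id}
Let $\psi$ solve \eqref{dirac} and $W=\Box^{-1}(\overline\psi\psi)$. Then
\begin{equation}\label{id1}
W(p)=2\im\int_0^{t_0}\langle U,Vru\rangle\,dr+\langle U_0,\beta\mc KU_0\rangle
\end{equation}
and
\begin{equation}\label{id2}
\mc KU_0=t_0\,\Pi_{-\omega}\psi_0(x_0+t_0\omega)+i\beta\int_0^{t_0}Vru\,dr.
\end{equation}
\end{lemma}

\begin{proof}
Let $w(x)=\psi(t_0-|x|,x_0+x)$ and $x=r\omega$. The chain rule and \eqref{dirac} give
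$$\alpha\cdot\nabla w=iV\beta w-2\Pi_\omega\p_t\psi,$$
while in polar coordinates $r\,\alpha\cdot\nabla w=(\alpha\cdot\omega)\p_r(rw)+\mc Kw$. We apply $\Pi_{-\omega}$, which removes the time derivative. As $\beta$ and $\mc K$ interchange the ranges of $\Pi_{\pm\omega}$, the result is the constraint
\begin{equation}\label{constraint}
\p_r(rv)=\mc Ku-iV\beta\, ru.
\end{equation}
Integrating over $[0,t_0]$ gives \eqref{id2}.

Next, we have $\overline\psi\psi=2\re(u^\dagger\beta v)$ on $C_p$ and $u=-\p_rU$. Since $U$ vanishes at $r=t_0$ and $rv$ vanishes at $r=0$, an integration by parts followed by \eqref{constraint} shows that
\begin{align*}
W(p)=2\re\int_0^{t_0}\langle u,\beta\, rv\rangle\,dr&=2\re\int_0^{t_0}\langle U,\beta\,\p_r(rv)\rangle\,dr\\
&=2\re\int_0^{t_0}\langle U,\beta\mc Ku\rangle\,dr+2\im\int_0^{t_0}\langle U,Vru\rangle\,dr.
\end{align*}
By the symmetry of $\beta\mc K$ we have $2\re\langle U,\beta\mc Ku\rangle=-\p_r\langle U,\beta\mc KU\rangle$, and \eqref{id1} follows.
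\end{proof}

When $V=0$, the lemma shows that $W(p)$ is determined by the values of $\psi_0$ on a single sphere. This exact cancellation is the form in which we use the null structure of $\overline\psi\psi$.

\section{Notation}\label{sec-notation}

We write $A\lesa B$ for $A\les CB$, and indicate what $C$ may depend on where this matters. Throughout,
$$a=\frac{1}{4\pi}\|\psi_0\|_{L^2}^2,\qquad W=\Box^{-1}(\overline\psi\psi).$$
For a function $f$ on $C_p$ we use the norms
$$\|f\|_2^2=\int_{\sph^2}\int_0^{t_0}|f|^2\,dr\,d\sigma,\qquad \|f\|_{X_p}^4=\int_{\sph^2}\Big(\int_0^{t_0}|f|^2\,dr\Big)^2d\sigma.$$
Thus $X_p=L^4_\omega L^2_r$.

\subsection{The current}
Let $\eta$ be the Minkowski product, with signature $(+,-,-,-)$. If $Y$ is timelike and future pointing, then integrating in the polar angle gives
\begin{equation}\label{sphere}
\int_{\sph^2}\frac{d\sigma}{\eta(Y,L_\omega)^2}=\frac1{\eta(Y,Y)}.
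\end{equation}
We let $D_p=\{(t,x):t\g0,\ |x-x_0|\les t_0-t\}$ be the solid cone, and for $z\in D_p$ we put $\tau(z)=\eta(p-z,p-z)^{\frac12}$.

As $V$ is real, the current $j=(|\psi|^2,\psi^\dagger\alpha\psi)$ satisfies $\p_\mu j^\mu=0$. For a Euclidean unit vector $(\xi,s)\in\RR^4$ we have $(\alpha\cdot\xi+s\beta)^2=I$, and so $\psi^\dagger(\alpha\cdot\xi+s\beta)\psi\les|\psi|^2$. Taking the supremum over $(\xi,s)$, we find that $j$ is causal and
\begin{equation}\label{fierz}
|\overline\psi\psi|\les\varrho,\qquad\text{where}\quad\varrho=\eta(j,j)^{\frac12}.
\end{equation}

\subsection{Solution operators}\label{subsec-local}
The classical formula for the retarded fundamental solution of $\Box+m^2$ shows that a solution of \eqref{DKG} satisfies
\begin{equation}\label{KG}
\phi=\phi_h+W-\mc T(\overline\psi\psi),\qquad (\mc TF)(p)=\int_{D_p}\frac{mJ_1(m\tau)}{4\pi\tau}F(z)\,dz.
\end{equation}
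Here $J_1$ is the Bessel function, and $\phi_h$ is the free Klein-Gordon wave with data $(\phi_0,\phi_1)$. The function $J_1(s)/s$ is bounded and integrable on $(0,\infty)$. By the conservation of the linear energy and the inequality
\begin{equation}\label{agmon}
\|f\|_{L^\infty(\RR^3)}^2\lesa\|\nabla f\|_{L^2}\|\nabla^2f\|_{L^2},
\end{equation}
both $\phi_h$ and $\nabla\phi_h$ are bounded on $\RR^{1+3}$.

We only need the local theory given by the energy method. Data in $H^\infty$ have a unique maximal solution in $C^\infty([0,T),H^\infty)$, and if $T<\infty$, then $|\psi|+|\phi|$ is unbounded on $[0,T)\times\RR^3$. Two smooth solutions whose data agree on a ball also agree on its domain of dependence. Since the system is time reversible, it suffices to work with $t\g0$.

\section{Linear Estimates}\label{sec-linear}

We require three estimates, all of which are proved in Section \ref{sec-proofs}. The first expresses the conservation of charge across cones and hyperboloids. It is essential that it does not involve $V$.

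\begin{lemma}[Flux bounds]\label{lem-flux}
Let $\psi$ solve \eqref{dirac}. Then
\begin{equation}\label{flux1}
2\|ru\|_2^2=\int_0^{t_0}\!\int_{\sph^2}\eta\big(j(p-rL_\omega),L_\omega\big)\,r^2\,d\sigma\,dr\les a,
\end{equation}
and for every Borel function $f\g0$,
\begin{equation}\label{flux2}
\frac1{4\pi}\int_{D_p}f(\tau)\,\varrho\,dz\les a\int_0^\infty f(s)\,ds.
\end{equation}
\end{lemma}

The other two are used to bound the two terms in \eqref{id1}.

\begin{lemma}[Hardy identity]\label{lem-hardy}
Let $f:[0,t_0]\times\sph^2\to\CC^4$ be smooth and $F(r,\omega)=\int_r^{t_0}f(r',\omega)\,dr'$. Then $\|F-rf\|_2=\|rf\|_2$. In particular $\|F\|_2\les2\|rf\|_2$.
\end{lemma}

\begin{lemma}[Sobolev inequality]\label{lem-sob}
If $f:\sph^2\to\CC^4$ is smooth, then $\|f\|_{L^4_\omega}\les2\|\mc Kf\|_{L^{4/3}_\omega}$.
\end{lemma}

\section{Bilinear Estimates}\label{sec-bilinear}

We first turn Lemma \ref{lem-id} into a pointwise bound.

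\begin{theorem}\label{thm-point}
Let $\psi$ solve \eqref{dirac}. Then
$$|W(p)|\les a\|V\|_{L^\infty(C_p)}+\big(\sqrt a\,\|V\|_{X_p}+\|\psi_0\|_{H^1}\big)^2.$$
\end{theorem}

\begin{proof}
Since $V$ is real, we may replace $U$ by $U-ru$ in the first term of \eqref{id1}. By Lemma \ref{lem-hardy} and \eqref{flux1}, this term is therefore bounded by
\begin{equation}\label{first}
2\|V\|_{L^\infty(C_p)}\|U-ru\|_2\|ru\|_2\les a\|V\|_{L^\infty(C_p)}.
\end{equation}
By H\"older's inequality and Lemma \ref{lem-sob}, the second term is bounded by $2\|\mc KU_0\|_{L^{4/3}_\omega}^2$. We estimate $\mc KU_0$ using \eqref{id2}. For the data we have the trace inequality
$$t_0^2\|\psi_0(x_0+t_0\omega)\|_{L^2_\omega}^2\les2\int_{t_0}^\infty\!\int_{\sph^2}\big(|\psi_0||\nabla\psi_0|\big)(x_0+r\omega)\,r^2\,d\sigma\,dr\les\frac1{4\pi}\|\psi_0\|_{H^1}^2.$$
For the integral, Cauchy-Schwarz in $r$, H\"older's inequality in $\omega$ and \eqref{flux1} give
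$$\Big\|\int_0^{t_0}Vru\,dr\Big\|_{L^{4/3}_\omega}\les\|V\|_{X_p}\|ru\|_2\les\sqrt{a/2}\,\|V\|_{X_p}.$$
Hence
\begin{equation}\label{KU}
\sqrt2\,\|\mc KU_0\|_{L^{4/3}_\omega}\les\sqrt a\,\|V\|_{X_p}+\|\psi_0\|_{H^1},
\end{equation}
which completes the proof.
\end{proof}

The trivial bound $\|V\|_{X_p}^2\les t_0\|V\|_{L^\infty}^2$ would only yield local existence. The next theorem shows that, for the field generated by the spinor, one power of the supremum can be traded for the charge.

\begin{theorem}\label{thm-X}
Let $\psi$ solve \eqref{dirac}. Then
$$\|W\|_{X_p}^2\les\tfrac92\,a\,\|W\|_{L^\infty(C_p)}.$$
\end{theorem}

\begin{proof}
Let $\Lambda=\|W\|_{L^\infty(C_p)}$. We may assume that $a,\Lambda>0$. The backward cone of any point of $C_p$ lies in $D_p$, so we can split the source according to its Lorentzian distance $\tau$ from $p$. For $\delta>0$ define on $C_p$
$$W_1=\Box^{-1}\big(\ind_{\{\tau\les\delta\}}\varrho\big),\qquad W_2=\Box^{-1}\big(\ind_{\{\tau>\delta\}}\varrho\big).$$
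By \eqref{fierz} and the positivity of \eqref{ret},
\begin{equation}\label{split}
|W|\les\min\{\Lambda,W_1\}+W_2\qquad\text{on }C_p.
\end{equation}

Both terms are estimated with the following change of variables. Fix $\omega$, and for $z$ in the interior of $D_p$ put $Y=p-z$. The vector $Y-rL_\omega$ is null exactly when
$$r=\frac{\tau^2}{2\eta(Y,L_\omega)}.$$
As its product with $L_\omega$ is positive, it is then future pointing and not parallel to $L_\omega$. Consequently
$$z=p-rL_\omega-r'L_{\omega'},\qquad r,r'>0,\quad r+r'<t_0,\quad\omega'\ne\omega,$$
is a one-to-one parametrisation of the interior of $D_p$. Its Jacobian with respect to $(r,r'\omega')\in\RR\times\RR^3$ has absolute value $1-\omega\cdot\omega'=\eta(Y,L_\omega)/r'$. Thus
\begin{equation}\label{jac}
r'\,d\sigma(\omega')\,dr'\,dr=\frac{dz}{4\pi\,\eta(Y,L_\omega)}.
\end{equation}

\textbf{The term $W_1$.} Applying \eqref{ret}, \eqref{jac}, \eqref{sphere} and \eqref{flux2} in turn,
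\begin{align*}
\int_{\sph^2}\int_0^{t_0}W_1\,r\,dr\,d\sigma&=\frac1{4\pi}\int_{D_p}\ind_{\{\tau\les\delta\}}\,\varrho\int_{\sph^2}\frac{\tau^2\,d\sigma}{2\eta(Y,L_\omega)^2}\,dz\\
&=\frac1{8\pi}\int_{D_p}\ind_{\{\tau\les\delta\}}\,\varrho\,dz\les\frac{a\delta}2.
\end{align*}
Any function $0\les f\les\Lambda$ on $[0,t_0]$ satisfies
$$\Big(\int_0^{t_0}f^2\,dr\Big)^2=2\int_0^{t_0}f(r)^2\int_0^rf(s)^2\,ds\,dr\les2\Lambda^3\int_0^{t_0}f\,r\,dr.$$
Using this on each ray, we obtain
\begin{equation}\label{near}
\|\min\{\Lambda,W_1\}\|_{X_p}^4\les a\delta\Lambda^3.
\end{equation}

\textbf{The term $W_2$.} Let $E=\{z\in D_p:\tau>\delta,\ \varrho>0\}$. On this set $j$ is timelike. We apply Cauchy-Schwarz on the backward cone of $p-rL_\omega$, followed by the bound \eqref{flux1} for that cone. This gives
$$W_2(p-rL_\omega)^2\les a\int_0^{t_0-r}\!\!\int_{\sph^2}\frac{\ind_E\,\varrho^2}{\eta(j,r'L_{\omega'})}\,r'\,d\sigma(\omega')\,dr',$$
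where $\ind_E$, $\varrho$ and $j$ are evaluated at $z=p-rL_\omega-r'L_{\omega'}$. Since $r'L_{\omega'}=Y-rL_\omega$, we have
$$\eta(Y,L_\omega)\,\eta(j,r'L_{\omega'})=\eta(P,L_\omega),\qquad\text{where}\quad P=\eta(j,Y)\,Y-\tfrac12\tau^2j.$$
The vector $P$ depends on $z$ but not on $\omega$. Integrating in $r$ and using \eqref{jac}, we deduce that
$$\int_0^{t_0}W_2(p-rL_\omega)^2\,dr\les\frac a{4\pi}\int_E\frac{\varrho^2}{\eta(P,L_\omega)}\,dz.$$
Now $\eta(P,P)=\frac14\tau^4\varrho^2$ and $\eta(P,Y)=\frac12\tau^2\eta(j,Y)>0$. Thus $P$ is timelike and future pointing, and by \eqref{sphere} the $L^2_\omega$ norm of $\eta(P,L_\omega)^{-1}$ equals $2\tau^{-2}\varrho^{-1}$. Minkowski's inequality and \eqref{flux2} therefore give
\begin{equation}\label{far}
\|W_2\|_{X_p}^2\les\frac a{4\pi}\int_E\frac{2\varrho}{\tau^2}\,dz\les\frac{2a^2}\delta.
\end{equation}

Finally we take $\delta=4a/\Lambda$. Then \eqref{split}, \eqref{near} and \eqref{far} imply that
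$$\|W\|_{X_p}\les\sqrt{2a\Lambda}+\sqrt{a\Lambda/2}=\sqrt{9a\Lambda/2}.\qedhere$$
\end{proof}

To propagate regularity we also need a differentiated form of Theorem \ref{thm-point}. Here only the leading constant matters.

\begin{proposition}\label{prop-deriv}
Let $T<\infty$, and let $\psi$ solve \eqref{dirac} on $[0,T)$ with $V$ bounded on $[0,T)\times\RR^3$. Fix $k\in\{1,2,3\}$ and put
$$\mu(t)=\sup_{[0,t]\times\RR^3}|\p_kV|,\qquad N(t)=1+\Big(\int_0^t\mu(s)^2\,ds\Big)^{\frac12}.$$
Then for every $p=(t_0,x_0)$ with $0<t_0<T$,
$$\|\p_k\psi(t_0)\|_{L^2}\les CN(t_0),\qquad|\p_kW(p)|\les a\,\mu(t_0)+CN(t_0),$$
where $C$ depends only on $T$, $\sup|V|$ and $\|\psi_0\|_{H^2}$.
\end{proposition}

\begin{proof}
We denote $\p_k$ by a dot, and write $N=N(t_0)$. For functions on $C_p$ the dot is the derivative in the $k$th component of $x_0$ with $(r,\omega)$ fixed, so that $\dot u=\Pi_\omega\dot\psi$. Differentiating \eqref{dirac} gives
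$$\p_t|\dot\psi|^2+\dv(\dot\psi^\dagger\alpha\dot\psi)=2\re\big(i\dot V\dot\psi^\dagger\beta\psi\big).$$
Integrating over $\RR^3$, we obtain $\|\dot\psi(t)\|_{L^2}\les\|\dot\psi_0\|_{L^2}+\|\psi_0\|_{L^2}\int_0^t\mu\lesa N$ for $t\les t_0$. Integrating the same identity over $D_p$ then gives $\|r\dot u\|_2\lesa N$, and hence $\|\dot U\|_2\lesa N$ by Lemma \ref{lem-hardy}.

We now differentiate \eqref{id1} to get
\begin{align*}
\dot W(p)=2\im\int_0^{t_0}\langle U,\dot Vru\rangle\,dr&+2\im\int_0^{t_0}\big(\langle\dot U,Vru\rangle+\langle U,Vr\dot u\rangle\big)\,dr\\
&+2\re\langle U_0,\beta\mc K\dot U_0\rangle.
\end{align*}
As in \eqref{first}, the first term is bounded by $a\mu(t_0)$. The second is $O(N)$ by Cauchy-Schwarz. For the third, Lemma \ref{lem-sob} and \eqref{KU} give $\|U_0\|_{L^2_\omega}\lesa1$, while the derivative of \eqref{id2} and the trace inequality give
$$\|\mc K\dot U_0\|_{L^2_\omega}\lesa\|\psi_0\|_{H^2}+\int_0^{t_0}\big(\mu(t_0-r)\|ru\|_{L^2_\omega}+\|r\dot u\|_{L^2_\omega}\big)\,dr\lesa N.\qedhere$$
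\end{proof}

\section{Proof of Global Well-posedness}\label{sec-gwp}

\begin{proof}[Proof of Theorem \ref{thm-main}]
The number $q_*/4\pi$ is the positive root of $a+\frac92a^2=1$. We can therefore fix $\epsilon>0$ such that
$$\theta=a+\tfrac92(1+\epsilon)a^2<1.$$
Let $(\psi,\phi)$ be the maximal solution, defined on $[0,T)$. The constants below may depend on the masses and the data.

\textbf{Step 1: The bound for $\phi$.} By \eqref{fierz} and \eqref{flux2},
$$|\mc T(\overline\psi\psi)|\les am\int_0^\infty|J_1(s)|\,\frac{ds}s.$$
Hence \eqref{KG} shows that $V=\phi-M$ satisfies $|V-W|\les B$ on $[0,T)\times\RR^3$, with $B$ independent of $T$. For $t<T$ let $\Lambda=\sup_{[0,t]\times\RR^3}|W|$, which is finite. If $p=(t_0,x_0)$ with $0<t_0\les t$, then Theorem \ref{thm-X} gives
$$\|V\|_{X_p}\les\sqrt{9a\Lambda/2}+B\sqrt t.$$
We insert this in Theorem \ref{thm-point} and take the supremum over $p$, to obtain
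\begin{align*}
\Lambda&\les a(\Lambda+B)+\Big(a\sqrt{9\Lambda/2}+B\sqrt{at}+\|\psi_0\|_{H^1}\Big)^2\\
&\les\theta\Lambda+aB+(1+\epsilon^{-1})\big(B\sqrt{at}+\|\psi_0\|_{H^1}\big)^2.
\end{align*}
As $\theta<1$, we conclude that $\|\phi(t)\|_{L^\infty}\les C(1+t)$ on $[0,T)$, with $C$ independent of $T$.

It remains to prove that $T=\infty$. Suppose that $T<\infty$, and from now on allow the constants to depend on $T$.

\textbf{Step 2: First derivatives.} By Step 1, Proposition \ref{prop-deriv} applies. Since the kernel of $\mc T$ is bounded, at time $t$ we have
$$|\p_k\mc T(\overline\psi\psi)|\lesa\int_0^t\|\psi(s)\|_{L^2}\|\p_k\psi(s)\|_{L^2}\,ds\lesa N(t).$$
The functions $\mu$ and $N$ are nondecreasing, so \eqref{KG} and Proposition \ref{prop-deriv} give $\mu(t)\les a\mu(t)+CN(t)$. As $a<1$, this implies
$$\mu(t)^2\lesa1+\int_0^t\mu(s)^2\,ds.$$
By Gronwall's inequality $\mu$ is bounded on $[0,T)$. This holds for each $k$, and so $\|\psi(t)\|_{H^1}$ is bounded as well.

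\textbf{Step 3: Second derivatives.} Let
$$\mc E(t)=1+\|\psi(t)\|_{H^2}+\|\phi(t)\|_{H^2}^2+\|\p_t\phi(t)\|_{H^1}^2.$$
Step 2 and \eqref{agmon} show that $\|\psi\|_{L^\infty}\lesa\mc E^{\frac12}$. Therefore
\begin{align*}
\|\overline\psi\psi\|_{H^1}&\lesa\|\psi\|_{L^\infty}\|\psi\|_{H^1}\lesa\mc E^{\frac12},\\
\|\phi\psi\|_{H^2}&\lesa\|\phi\|_{L^\infty}\|\psi\|_{H^2}+\|\phi\|_{H^2}\|\psi\|_{L^\infty}\lesa\mc E.
\end{align*}
The energy inequalities for the two equations now give $\mc E(t)\lesa1+\int_0^t\mc E$. Thus $\mc E$ is bounded on $[0,T)$. In particular $\psi$ and $\phi$ are bounded, which contradicts the continuation criterion in Subsection \ref{subsec-local}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-large}]
Let $\Sigma$ be the set of points $x_*$ for which \eqref{conc} holds for all $t\in[0,T)$. The balls in \eqref{conc} belonging to finitely many distinct points are disjoint when $t$ is close to $T$. By the conservation of charge, $\Sigma$ thus has at most $\|\psi_0\|_{L^2}^2/q_*$ elements.

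If $x_1\notin\Sigma$, there exist $t_1<T$ and $\epsilon>0$ such that $\psi(t_1)$ has charge less than $q_*$ in the ball $|x-x_1|\les T-t_1+2\epsilon$. Choose a smooth cutoff $0\les\chi\les1$, supported in this ball and equal to $1$ for $|x-x_1|\les T-t_1+\epsilon$. By Theorem \ref{thm-main}, the data $(\chi\psi,\phi,\p_t\phi)(t_1)$ generate a global smooth solution. It coincides with $(\psi,\phi)$ on
$$\{\,t_1\les t<T,\ |x-x_1|\les T-t+\epsilon\,\},$$
and so provides the required extension near $(T,x_1)$.

In the same way, using a cutoff at time $0$ which vanishes on a large ball and equals $1$ near infinity, we see that $(\psi,\phi)$ is bounded on $[0,T)\times\{|x|\g R\}$ for some $R$. If $\Sigma$ were empty, then by compactness the solution would be bounded on all of $[0,T)\times\RR^3$. This is impossible as $T<\infty$.
\end{proof}

The hypothesis of Theorem \ref{thm-main} can be relaxed with the help of a symmetry observed by Galindo \cite{Ga}. Let $\mc C\psi=i\gamma^2\psi^*$ be the charge conjugate of $\psi$, where $^*$ is complex conjugation. The following condition describes an explicit neighbourhood of the Majorana spinors considered in \cite{CG,CH3}, and does not involve the scalar data.

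\begin{corollary}\label{cor-maj}
Theorems \ref{thm-main} and \ref{thm-scat} remain true if the assumption $\|\psi_0\|_{L^2}^2<q_*$ is replaced with
$$\|\psi_0+\mc C\psi_0\|_{L^2}\,\|\psi_0-\mc C\psi_0\|_{L^2}<2q_*.$$
\end{corollary}

\begin{proof}
The map $\mc C$ is an antiunitary involution which commutes with $\alpha^k$ and with $i\beta$. Hence $\psi_\pm=\frac12(\psi\pm\mc C\psi)$ solve \eqref{dirac} whenever $\psi$ does, and pointwise we have $\psi_\pm^\dagger\beta\psi_\pm=0$ and $\re(\psi_+^\dagger\psi_-)=0$. It follows that, for $\kappa>0$, the invertible map $\psi\mapsto\kappa\psi_++\kappa^{-1}\psi_-$ preserves $\overline\psi\psi$, and so takes solutions of \eqref{DKG} to solutions with the same $\phi$. The new charge is $\kappa^2\|\psi_+\|_{L^2}^2+\kappa^{-2}\|\psi_-\|_{L^2}^2$. Its infimum over $\kappa$ is $2\|\psi_+\|_{L^2}\|\psi_-\|_{L^2}$, which is less than $q_*$ by assumption.
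\end{proof}

\section{Decay and Scattering}\label{sec-scat}

Here we use the conformal method, as in \cite{CBC}. A conformal inversion takes timelike infinity to a finite point. Since it preserves the charge, Theorem \ref{thm-main} shows that the transformed solution is smooth at this point.

Let $\mc D=\p_t+\alpha\cdot\nabla$. We use the same symbol in the variables $(s,y)$. On the cone $\{s<-|y|\}$ define
$$\Omega=s^2-|y|^2,\qquad\iota(s,y)=\Omega^{-1}(-s,y),\qquad Z_\pm=-(s\pm\alpha\cdot y).$$
The map $\iota$ is a diffeomorphism onto $\{t>|x|\}$, and $\Omega=(t^2-|x|^2)^{-1}$ if $(t,x)=\iota(s,y)$. We have $Z_+Z_-=\Omega$, $\beta Z_+=Z_-\beta$ and $\mc D\Omega=-2Z_-$. It follows that $\mc D(\Omega^{-2}Z_+)=0$, and that the components of $\iota$ satisfy
$$(\mc D\iota^0)Z_+=\frac{-Z_+-2s}{\Omega}=\frac{Z_-}{\Omega},\qquad(\mc D\iota^k)Z_+=\frac{\alpha^kZ_++2y_k}{\Omega}=\frac{Z_-\alpha^k}{\Omega}.$$
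Hence, for any smooth spinor $\zeta$, the chain rule gives
\begin{equation}\label{cov}
\mc D\big(\Omega^{-2}Z_+\,\zeta\circ\iota\big)=\Omega^{-3}Z_-\,(\mc D\zeta)\circ\iota.
\end{equation}
We also have $Z_+\beta Z_+=\Omega\beta$, and the classical identity $\Box(\Omega^{-1}\phi\circ\iota)=\Omega^{-3}(\Box\phi)\circ\iota$. Consequently, if $(\psi,\phi)$ solves the massless system, then so does
$$\widetilde\psi=\Omega^{-2}Z_+\,\psi\circ\iota,\qquad\widetilde\phi=\Omega^{-1}\phi\circ\iota.$$

\begin{proof}[Proof of Theorem \ref{thm-scat}]
After a scaling and a translation in time, we may assume that the data are given at $t=2$ and supported in $|x|\les1$. By Theorem \ref{thm-main} the solution is global, and it is supported in $|x|\les1+|t-2|$.

The disc $\{s=-1,\ |y|<1\}$ is mapped by $\iota$ onto the hyperboloid
$$t=h(x)=\tfrac12+\big(\tfrac14+|x|^2\big)^{\frac12}.$$
On it $|x|^2=t^2-t$, so the part with $t>2$ lies outside the support of the solution. Thus the data of $(\widetilde\psi,\widetilde\phi)$ at $s=-1$ are smooth and compactly supported in the disc. On the disc we have $x=y/\Omega$, and so
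$$dx=\frac{1+|y|^2}{\Omega^4}\,dy,\qquad\nabla h=\frac{2y}{1+|y|^2},\qquad Z_+^2=1+|y|^2-2\alpha\cdot y.$$
Therefore $|\widetilde\psi|^2\,dy=(|\psi|^2-\nabla h\cdot\psi^\dagger\alpha\psi)\,dx$. In other words, the charge of $\widetilde\psi$ is the flux of $j$ through the hyperboloid, which equals $\|\psi_0\|_{L^2}^2<q_*$. We extend these data by zero and apply Theorem \ref{thm-main} again. By uniqueness in the domain of dependence, $(\widetilde\psi,\widetilde\phi)$ and all of its derivatives are bounded on $\{-1\les s<-|y|\}$.

The image of this set under $\iota$ contains $\mc R=\{t\g2,\ |x|\les t-1\}$, since $t\Omega\les1$ on $\mc R$. The decay estimates now follow from the formulae
$$\phi=\Omega\,\widetilde\phi,\qquad\psi=\Omega^2(t+\alpha\cdot x)\,\widetilde\psi.$$

These estimates only give $\|\phi\psi\|_{L^2}\lesa t^{-1}$, so for scattering we pass to the second order equation. As $\Box=\beta\mc D\beta\mc D$, we have $\Box\psi=i\beta\mc D(\phi\psi)$. Applying \eqref{cov} with $\zeta=\phi\psi$, and writing $F=\widetilde\phi\,\widetilde\psi$, we find
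$$(\Box\psi)\circ\iota=i\beta\,\Omega^2Z_+\mc D(\Omega F)=i\beta\,\Omega^3\big(Z_+\mc DF-2F\big),\qquad(\Box\phi)\circ\iota=\Omega^3\,\widetilde\psi^\dagger\beta\widetilde\psi.$$
On $\mc R$, every $(t,x)$ derivative of $\Omega$ is $O(\Omega)$, and every $(t,x)$ derivative of $(s,y)$ is bounded. So if $f$ is either $\psi$ or $\phi$, then $\Box f$ and each of its derivatives are $O(t^{-3}(t-|x|)^{-3})$ on $\mc R$. For $t\g2$ this implies
$$\|\Box f(t)\|_{H^k}\lesa t^{-2},\qquad\|\Box f(t)\|_{\dot H^{-1}}\lesa\|\Box f(t)\|_{L^{6/5}}\lesa t^{-\frac43}.$$
Hence
$$f_\infty(t)=f(t)+\int_t^\infty\frac{\sin((t-t')|\nabla|)}{|\nabla|}\,\Box f(t')\,dt'$$
is a free wave, and both $f-f_\infty$ and its time derivative tend to zero in every $H^k$. Finally, $\mc D\psi_\infty$ is annihilated by $\p_t-\alpha\cdot\nabla$, so its $L^2$ norm is constant. This norm tends to zero, because $\|\mc D\psi\|_{L^2}=\|\phi\psi\|_{L^2}\lesa t^{-1}$. Thus $\mc D\psi_\infty=0$.
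\end{proof}

\section{Proof of the Linear Estimates}\label{sec-proofs}

\begin{proof}[Proof of Lemma \ref{lem-flux}]
On $C_p$ we have $\eta(j,L_\omega)=\psi^\dagger(I+\alpha\cdot\omega)\psi=2|u|^2$. Integrating $\p_\mu j^\mu=0$ over $D_p$ gives
$$4\pi\int_0^{t_0}\!\int_{\sph^2}\eta(j,L_\omega)\,r^2\,d\sigma\,dr=\int_{|x-x_0|\les t_0}|\psi_0|^2\,dx\les4\pi a,$$
which is \eqref{flux1}.

The inequality \eqref{flux2} compares two measures on $(0,\infty)$, so it suffices to take $0\les f\in C_0^\infty((0,\infty))$. Let $F(s)=\int_0^sf$. The vector $\nu=(p-z)/\tau$ is unit, timelike and future pointing, and $j^\mu\p_\mu\tau=-\eta(j,\nu)$. By the reversed Cauchy-Schwarz inequality, $\eta(j,\nu)\g\varrho$. Since $F(\tau)$ vanishes near $C_p$, the divergence theorem gives
$$\int_{D_p}f(\tau)\varrho\,dz\les-\int_{D_p}\p_\mu\big(F(\tau)j^\mu\big)\,dz=\int_{|x-x_0|\les t_0}F(\tau(0,x))|\psi_0|^2\,dx\les4\pi a\int_0^\infty f.\qedhere$$
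\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-hardy}]
We have $|F-rf|^2-|rf|^2=\p_r(r|F|^2)$, and $r|F|^2$ vanishes at $r=0$ and at $r=t_0$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem-sob}]
Fix $\omega'\in\sph^2$ and write $A=\alpha\cdot\omega$, $A'=\alpha\cdot\omega'$ and $c=\omega\cdot\omega'$. The matrix
$$G(\omega)=\frac{\alpha\cdot(\omega-\omega')}{|\omega-\omega'|^2}=\frac{A-A'}{2(1-c)}$$
is Hermitian and has norm $|\omega-\omega'|^{-1}$. Since $\nabla_\omega c=\omega'-c\omega$ and $(A'-cA)(A-A')=(c-1)(I+AA')$, for $\omega\ne\omega'$ we have
$$\alpha\cdot\nabla_\omega G=\frac{2I}{2(1-c)}-\frac{I+AA'}{2(1-c)}=AG.$$
That is, $\mc KG=0$ away from $\omega'$. On the boundary of the geodesic disc of radius $\epsilon$ about $\omega'$, with outer conormal $n$, we have $G=\epsilon^{-1}\alpha\cdot n+O(1)$. We integrate \eqref{green} over the complement of this disc and let $\epsilon\to0$. As the area element is $4\pi\,d\sigma$, this gives $4\pi\int G\,\mc Kf\,d\sigma=-2\pi f(\omega')$. Hence
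$$|f(\omega')|\les2\int_{\sph^2}\frac{|\mc Kf(\omega)|}{|\omega-\omega'|}\,d\sigma(\omega).$$
The lemma now follows from Lieb's sharp Hardy-Littlewood-Sobolev inequality \cite[Theorem 3.1]{Li}. On $\sph^2$ with the probability measure, this states that
$$\Big\|\int_{\sph^2}\frac{h(\omega)}{|\omega-\omega'|}\,d\sigma(\omega)\Big\|_{L^4_{\omega'}}\les\|h\|_{L^{4/3}_\omega},$$
with equality for constant $h$.
\end{proof}

\end{document}
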